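\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cA{{\mathscr A}}
\def\cO{{\mathscr O}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\cX{{\mathcal X}}
\def\fm{{\mathfrak m}}
\def\be{{\mathbf e}}
\def\one{{\mathbf 1}}
\def\Mbar{\overline{\mathcal M}_g}
\def\vp{\varphi}
\def\SL{\operatorname{SL}}
\def\GL{\operatorname{GL}}
\def\Bun{\operatorname{Bun}}
\def\Proj{\operatorname{Proj}}
\def\Spec{\operatorname{Spec}}
\def\Hom{\operatorname{Hom}}
\def\Aut{\operatorname{Aut}}
\def\coker{\operatorname{coker}}
\def\Res{\operatorname{Res}}
\def\tr{\operatorname{tr}}
\def\rk{\operatorname{rk}}
\def\gr{\operatorname{gr}}
\def\diag{\operatorname{diag}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{notn}[thm]{Notation}
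\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The conformal blocks compactification]{A modular interpretation of
the conformal blocks compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that Proj of the algebra of $\SL_r$ conformal blocks
over the moduli of stable curves is the good moduli space of a flat stack of
torsion-free sheaves with trivialized determinant. We also describe its points
over every stable curve. This answers questions of Belkale--Gibney and Wilson.
\end{abstract}
\maketitle

\section{Introduction}

The moduli spaces of semistable $\SL_r$-bundles on smooth complex curves of
genus $g\geq 2$ form a flat projective family over $\mathcal M_g$. Belkale and
Gibney \cite{bg} extended this family to $\Mbar$, by proving that the algebra
$\cA$ of conformal blocks is finitely generated and taking $\cX=\Proj\cA$. The
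extension is flat and projective, has normal irreducible fibers, and involves
no choice of polarization. Finite generation has since been proved for
parabolic weights and for further groups \cite{my,wi,zz}.

The construction does not say what $\cX$ parametrizes over a singular curve.
The problem of finding a modular interpretation was posed in
\cite[\S 11]{bg}, where one obstacle identified is the lack of a determinant for
torsion-free sheaves. Wilson \cite{wi} described each fiber of $\cX$ as a
quotient of the normalization of the closure of the locus of bundles in a
parameter space of singular principal bundles. Since that description does not
commute with base change, he asked for one valid in families, and raised the
possibility that there is none.

In this paper, we give such an interpretation. An \emph{$\SL_r$-sheaf} is a
torsion-free sheaf $F$ with a map $\delta:\bigwedge^rF\to\cO$ satisfying a trace
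identity (Definition \ref{sl-def}). We compute the deformations of such a pair at
a node (Theorem \ref{calc}). They are given by square matrices with $PQ=QP=t$
whose complementary minors agree up to powers of $t$. From this we find that the
stack of $\SL_r$-sheaves is flat over $\Mbar$ with normal Cohen-Macaulay fibers
(Theorem \ref{flat}). We call $(F,\delta)$ semistable if $F$ is semistable for
\emph{some} polarization, and prove a semistable reduction theorem (Theorem
\ref{reduction}). Our main result is that $\cX$ is the good moduli space of the
stack of semistable $\SL_r$-sheaves (Theorem \ref{main}).

It follows that $\cX$ corepresents this moduli problem after any base change.
Thus for $\SL_r$ it meets all three requirements for a compactification listed in
\cite[\S 1]{wi}. We also show that its points over a stable curve are exactly the
isomorphism classes of polystable $\SL_r$-sheaves (Theorem \ref{points}).

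Several ingredients have earlier sources. The limit of the fixed determinant
locus among torsion-free sheaves was the subject of conjectures of Nagaraj and
Seshadri \cite{ns}, settled by Sun \cite{su1,su2}. Pairs $(F,\delta)$, without our
trace identity, are the case of $\SL_r$ of the singular principal bundles of
Schmitt and Mu\~noz Casta\~neda \cite{sc,ms}. The trace identity is modeled on
Kottwitz's determinant condition \cite{kot}. The equations $PQ=QP=t$ come from
Faltings \cite{fa}, who also treated orthogonal and symplectic sheaves. The idea
of using all polarizations at once is due to Belkale and Gibney, who proposed it as
an approach to an open subset of the fibers of $\cX$. For a different flat
degeneration, to an irreducible curve with one node, see Balaji \cite{ba}.

\section{Review of torsion-free sheaves and conformal blocks}

We work over $\CC$, and fix $r,g\geq2$. An Artin ring means a finite-dimensional
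local $\CC$-algebra. Throughout, $\pi:X\to T$ is a family of stable curves of
genus $g$. A {\bf marking} of $X/T$ is a collection of sections $p_1,\dots,p_n$
of the smooth locus which meet every component of every fiber. Markings exist
\'etale locally on $T$.

A {\bf torsion-free sheaf} on $X/T$ is a coherent sheaf $F$, flat over $T$, whose
fibers are pure of dimension $1$ and have rank $r$ on every component. It is
locally free on the smooth locus of $\pi$. Those with $\chi=r(1-g)$ on fibers form
an algebraic stack $\cU$, locally of finite type over $\Mbar$. It carries the
line bundle $\Theta=(\det R\pi_*F)^{-1}$.

\begin{defn} Given a marking, a {\bf polarization} is a vector
$\be=(e_\nu)\in\QQ^n$ with $\sum e_\nu=g-1$. For a coherent sheaf $G$ on a fiber,
let $\rk_\nu G$ be its length at the generic point of the component met by $p_\nu$,
and set
$$\chi_\be(G)=\chi(G)+\textstyle\sum_\nu e_\nu\rk_\nu G.$$
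A sheaf $F$ in $\cU$ has $\chi_\be(F)=0$. It is {\bf $\be$-semistable} if
$\chi_\be(G)\leq0$ for all $G\subseteq F$. It is {\bf $\be$-polystable} if moreover
every $G\subseteq F$ with $\chi_\be(G)=0$ is a direct summand.
\end{defn}

On a given fiber, only the sum of the $e_\nu$ over each component matters. Hence
the notion of being semistable, or polystable, for some polarization does not
depend on the marking. On a smooth fiber every $\be$ gives the usual
semistability. We will occasionally allow $\be$ to be real. We write
$$\Theta_\be=\Theta\otimes\textstyle\bigotimes_\nu(\det p_\nu^*F)^{-e_\nu},$$
a suitable power of which is a line bundle. For good moduli spaces we refer to
\cite{al}.

\begin{thm}\label{simpson} Fix a marking of $X/T$ and a polarization $\be$.
\begin{enumerate}
\item[(i)] \cite[\S 1]{si} If $T$ is affine of finite type, the $\be$-semistable
sheaves form an open substack $\cU_T^\be\subseteq\cU_T$ of finite type, whose
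closed points are the $\be$-polystable sheaves. It has a good moduli space
$U_T^\be$, projective over $T$, and a positive power of $\Theta_\be$ descends to an
ample line bundle on $U_T^\be$.
\item[(ii)] \cite{la}, \cite[Thm.\ 2.B.1]{hl} If $T=\Spec\CC[[\tau]]$, every
$\be$-semistable sheaf on the generic fiber extends to a torsion-free sheaf on
$X/T$ with $\be$-semistable special fiber.
\end{enumerate}
\end{thm}

To translate from the references, choose an integer $m>\max e_\nu$ and a
sufficiently divisible $d>0$, and put $M=\cO(m\sum p_\nu)$ and
$H=\cO(\sum d(m-e_\nu)p_\nu)$. Then $F$ is $\be$-semistable if and only if
$F\otimes M$ is semistable with respect to $H$. Its Hilbert polynomial $\rho(k)$ is
a positive multiple of $k+1/d$. Simpson's ample bundle is
$\lambda_l^{\rho(k)}\otimes\lambda_k^{-\rho(l)}$ for $l\gg k\gg0$, where
$\lambda_k=\det R\pi_*(F\otimes M\otimes H^k)$. Up to line bundles from $T$ we have
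$\lambda_k=\Theta^{-1}\otimes\bigotimes(\det p_\nu^*F)^{m+kd(m-e_\nu)}$, so Simpson's
bundle is a positive power of $\Theta_\be$. Compare \cite[\S\S 3--4]{bg}.

Let $\Bun\to\Mbar$ be the smooth stack of $\SL_r$-bundles. Its fibers $\Bun_C$ are
irreducible \cite[Prop.\ 5.1]{bf}. Let $\cA_m$ be the direct image of $\Theta^m$ from
$\Bun$ to $\Mbar$, and let $\cA=\bigoplus_{m\geq0}\cA_m$.

\begin{thm}\label{blocks} \cite[Thm.\ 1.7]{bf}, \cite[Thms.\ 1.1--1.3]{bg}
Up to twisting by a line bundle, $\cA_m$ is the vector bundle of conformal blocks
for $\mathfrak{sl}_r$ at level $m$. Its fiber at $C$ is $H^0(\Bun_C,\Theta^m)$. The
algebra $\cA$ is finitely generated, and $\cX=\Proj\cA$ is flat and projective over
$\Mbar$.
\end{thm}

\section{The calculation at a node}

We begin with the moduli problem. If $\vp:\cO^r\to F$ is an injection into a vector
bundle, then $\coker\vp$ and the divisor of $\det\vp$ define the same zero-cycle. We
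ask that this remain true, infinitesimally as well, when $F$ is only torsion-free and
the determinant is taken by means of $\delta$.

\begin{defn}\label{sl-def} Let $T$ be of finite type. An {\bf $\SL_r$-sheaf} on $X/T$
is a torsion-free sheaf $F$ with a homomorphism $\delta:\bigwedge^rF\to\cO_X$
satisfying the following conditions.
\begin{enumerate}
\item[(I)] $\delta$ is an isomorphism at the generic points of every fiber.
\item[(II)] Let $\Spec R\to T$ be any map with $R$ an Artin ring, and let $A$ be the
complete local ring of $X_R$ at any closed point. Let $\vp:A^r\to F\otimes A$ be
injective modulo $\fm_R$, and put $s=\delta(\vp_1\wedge\dots\wedge\vp_r)\in A$. Then
$$\tr_R(f\mid\coker\vp)=\tr_R(f\mid A/sA)\quad\text{for all }f\in A.$$
\end{enumerate}
It is {\bf semistable} if on each geometric fiber $F$ is $\be$-semistable for some
$\be$. An $\SL_r$-sheaf on a single curve is {\bf polystable} if $F$ is
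$\be$-polystable for some $\be$. We write $\cS$ for the stack of $\SL_r$-sheaves over
$\Mbar$, and $\cS^{ss}$ for the semistable locus.
\end{defn}

Both modules in (II) are finite and free over $R$, being cokernels of maps of flat
modules which are injective on the closed fiber. We will see in Theorem \ref{flat}
that (II) forces $\chi(F)=r(1-g)$ on fibers.

\begin{notn} Let $R$ be an Artin ring, $t\in\fm_R$, and $A=R[[x,y]]/(xy-t)$. Since $t$
is nilpotent, $K:=A[1/(x+y)]$ is $R((x))\times R((y))$. We call the two factors the
branches. Every $f\in A$ is uniquely of the form
$f_0+\sum_{k>0}f_kx^k+\sum_{k>0}f_k'y^k$. For $f\in A$ and $u\in K^\times$, put
$$\langle f,u\rangle=\Res_xf\,\frac{du}{u}+\Res_yf\,\frac{du}{u}\in R.$$
At a smooth point we use the same notation, with $A=R[[x]]$ and a single branch.

Let $V$ and $W$ be two copies of $\CC^a$, and identify their top exterior powers
with $\CC$. Given matrices $P:V\otimes R\to W\otimes R$ and
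$Q:W\otimes R\to V\otimes R$, put
$$\Phi(P,Q)=\begin{pmatrix}y&-Q\\-P&x\end{pmatrix},\qquad
\Psi(P,Q)=\begin{pmatrix}x&Q\\P&y\end{pmatrix}.$$
If $PQ=QP=t$, then $\Phi\Psi=xy-t$. The cokernel $F(P,Q)$ of $\Phi$ on
$(V\oplus W)\otimes R[[x,y]]$ is then an $A$-module, flat over $R$. It is generated by
$V$ and $W$, with relations $yv=Pv$ and $xw=Qw$. The standard basis of $V$ is a basis
on the $x$-branch, and that of $W$ is a basis on the $y$-branch. For
$F=F(P,Q)\oplus A^{r-a}$, we record a trivialization of $\bigwedge^r(F\otimes K)$ by
its values $(\alpha,\beta)\in K^\times$ on these two bases, each followed by the
standard basis of $A^{r-a}$. We write $\delta_{i,j}$ for the trivialization
$(x^i,y^j)$.

Finally, for $i,j\geq1$ and $a=i+j$, let $B_{i,j}$ be the $\CC[t]$-algebra generated
by the entries of $P$ and $Q$, subject to $PQ=QP=t$ and to
\begin{equation}\label{minors}
\begin{aligned}
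Pv\wedge w&=t^{k-j}\,(v\wedge Qw)&&\text{if }k\geq j,\\
v\wedge Qw&=t^{j-k}\,(Pv\wedge w)&&\text{if }k\leq j,
\end{aligned}
\end{equation}
for all $0\leq k\leq a$, $v\in\bigwedge^kV$ and $w\in\bigwedge^{a-k}W$.
\end{notn}

By a local $\SL_r$-sheaf over $R$ we mean a finite $A$-module $F$, flat over $R$,
whose closed fiber is torsion-free of rank $r$ on each branch, together with a map
$\delta$ satisfying (I) and (II).

\begin{thm}\label{calc} If $F$ is free, then $(F,\delta)$ is a local $\SL_r$-sheaf if
and only if $\delta$ is an isomorphism. The local $\SL_r$-sheaves at a node which are
not free are, up to isomorphism, exactly the pairs
$$\bigl(F(P,Q)\oplus A^{r-a},\ \delta_{i,j}\bigr),\qquad i,j\geq1,\quad a=i+j\leq r,$$
where $(t,P,Q)$ is an $R$-point of $\Spec B_{i,j}$ supported at the origin. Moreover,
if $R\to\bar R$ is surjective and $(F,\delta)$ is a local $\SL_r$-sheaf over $R$, then
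any such presentation of its reduction to $\bar R$ lifts to one of $(F,\delta)$.
\end{thm}

\begin{proof} We use Lemmas \ref{residue} and \ref{faltings} below. By the first,
(II) may be tested on a single $\vp$, and reads
$\tr_R(f\mid\coker\vp)=\langle f,s\rangle$. If $F$ is free, take $\vp$ to be an
isomorphism. Then (II) holds if $s$ is a unit, and the case $f=1$ gives the converse.

Otherwise, by the second lemma we may suppose that $F=F(P,Q)\oplus A^{r-a}$, with $a>0$
and $P,Q\equiv0$ modulo $\fm_R$. A map $\delta$ satisfying (I) is the same as a
trivialization $(\alpha,\beta)$ which carries $\bigwedge^rF$ into $A\subset K$.

We first work out (II). Let $\vp$ be given by the diagonal $\CC^a\to V\oplus W$ and the
basis of $A^{r-a}$. Its cokernel is $R^a$, with $x$ acting as $-Q$ and $y$ as $-P$, and
$$s=\bigl(\alpha\det(1+Q/x),\ \beta\det(1+P/y)\bigr).$$
We have $d\log\det(1+Q/x)=\sum_{k>0}\tr((-Q)^k)\,x^{-k-1}dx$, and likewise on the other
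branch. Therefore
$$\langle f,s\rangle=\langle f,(\alpha,\beta)\rangle+\tr_R(f\mid\coker\vp)-af_0,$$
and (II) says that $\langle f,(\alpha,\beta)\rangle=af_0$ for all $f$.

A unit of $R((x))$ is a product of a power of $x$, a unit of $R[[x]]$, and the
exponential of an element of $x^{-1}\fm_R[x^{-1}]$. Absorbing the positive parts on
both branches into a unit of $A$, we can write
$$(\alpha,\beta)=c\cdot\Bigl(x^i\exp\textstyle\sum_{k>0}\alpha_kx^{-k},\ \
u\,y^j\exp\sum_{k>0}\beta_ky^{-k}\Bigr)$$
with $c\in A^\times$, $u\in R^\times$, $i,j\in\ZZ$, and finite sums with nilpotent
coefficients. By Lemma \ref{residue}, $c$ does not contribute to the pairing, so
$$\langle f,(\alpha,\beta)\rangle=(i+j)f_0-\sum_{k>0}k(\alpha_kf_k+\beta_kf_k').$$
Thus (II) holds if and only if
\begin{equation}\label{shape}
(\alpha,\beta)=c\cdot(x^i,uy^j)\quad\text{with } i+j=a.
\end{equation}
Here $c$ and $u$ are unique, since $(1,u)$ lies in $A$ only for $u=1$. We can make
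$u=1$ by rescaling one basis vector of $W\otimes R$, which changes $P$ and $Q$
accordingly. We can then make $c=1$ by multiplying $F$ by an $r$th root of $c$.

It remains to see when $\delta_{i,j}$ takes values in $A$. Wedges of more than $a$
elements of $F(P,Q)$ vanish over $K$. So we need only consider $v\wedge w$, for
$v\in\bigwedge^kV$ and $w\in\bigwedge^{a-k}W$, wedged with the basis of $A^{r-a}$. The
value of $\delta_{i,j}$ on this element is
$$\bigl(x^{k-j}\,(v\wedge Qw),\ y^{j-k}\,(Pv\wedge w)\bigr).$$
An element of $A$ is determined by its terms of nonnegative degree on the $x$-branch
and of positive degree on the $y$-branch. Hence this pair lies in $A$ exactly when
\eqref{minors} holds. Modulo $\fm_R$, the equation for $k=0$ would read $1=0$ if
$j\leq0$, as would the equation for $k=a$ if $j\geq a$. So $i,j\geq1$.

For the last assertion, lift the presentation of $F$ by Lemma \ref{faltings}. By
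uniqueness, $c$ and $u$ in \eqref{shape} reduce to $1$ over $\bar R$. If we use the
$r$th root of $c$ which reduces to $1$, the two normalizations above do not alter the
presentation over $\bar R$.
\end{proof}

The first lemma is Tate's description of residues \cite{ta}, with coefficients in $R$.

\begin{lem}\label{residue} We have $\langle f,c\rangle=0$ for $c\in A^\times$. If
$\gamma$ is a square matrix over $A$ which is injective modulo $\fm_R$, then
$$\tr_R(f\mid\coker\gamma)=\langle f,\det\gamma\rangle.$$
Consequently, given {\rm(I)}, if the identity in {\rm(II)} holds for one $\vp$ then it
holds for all.
\end{lem}

\begin{proof} We treat a node, a smooth point being simpler. For the derivation
$D=x\partial_x-y\partial_y$ of $A$, we have $dc=Dc\,dx/x$ on one branch and
$dc=-Dc\,dy/y$ on the other. The element $fDc/c\in A$ has the same constant term on
both branches, so $\langle f,c\rangle=0$.

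Changing $\gamma$ by terms of high order multiplies it on the right by a matrix
invertible over $A$, which affects neither side of the formula. So we may assume that
its entries are polynomials. Say that $\gamma$ has size $m$. An $R$-linear operator on
the free module $K^m$ with finitely generated image will be said to have finite rank;
such an operator has a trace. Let $\varpi_0$ be the operator which deletes polar parts
on both branches. Since $t$ is nilpotent, there is a projection $\varpi$ onto $A^m$
such that $\varpi-\varpi_0$ has finite rank. The operator
$$f(\varpi-\gamma\varpi\gamma^{-1})=f[\varpi,\gamma]\gamma^{-1}$$
has finite rank, maps $K^m$ into $A^m$, kills $\gamma A^m$, and induces $f$ on
$\coker\gamma$. Its trace is therefore $\tr_R(f\mid\coker\gamma)$. As $f$ commutes with
$\gamma$, replacing $\varpi$ by $\varpi_0$ does not change the trace. On one branch, we
compute directly that $\tr(b[\varpi_0,x^k])=\Res b\,d(x^k)$ for $b\in R((x))$. Hence the
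trace is the sum of the residues of $f\tr(\gamma^{-1}d\gamma)$, as required.

Replacing $\vp$ by $\vp\gamma$ thus adds $\langle f,\det\gamma\rangle$ to both sides of
(II). Any two choices $\vp,\vp'$ satisfy $\vp\gamma=\vp'\gamma'$ for suitable
$\gamma,\gamma'$, which gives the last assertion.
\end{proof}

The second lemma is due to Seshadri \cite{se} over a field and to Faltings \cite{fa} in
general. We include the lifting argument in the form that we use.

\begin{lem}\label{faltings} Let $F$ be a finite $A$-module, flat over $R$, whose closed
fiber is torsion-free of rank $r$ on each branch. Then $F\cong F(P,Q)\oplus A^{r-a}$ for
some $a$ and some $P,Q\equiv0$ modulo $\fm_R$. Any such isomorphism over a quotient
$\bar R$ of $R$ lifts to $R$.
\end{lem}

\begin{proof} For $R=\CC$ this is \cite[Part 8, Prop.\ 2]{se}. By induction it suffices
to lift along $R\to\bar R=R/\epsilon R$, with $\epsilon\fm_R=0$. The closed fiber $F_0$
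is a maximal Cohen-Macaulay module over the Gorenstein ring $A_0=A/\fm_RA$, so
$\operatorname{Ext}^1_{A_0}(F_0,A_0)=0$. Hence the projection onto the free summand
lifts, as does its section, and we may assume $a=r$.

By flatness, the presentation matrix lifts to a matrix $\Phi=\Phi(P,Q)+\epsilon\Xi$
presenting $F$ over $R[[x,y]]$. Here $P,Q$ are arbitrary lifts and $\Xi$ has entries in
$\CC[[x,y]]$. Changes of basis which are trivial modulo $\epsilon$ alter $\Xi$ by
arbitrary left and right multiples of $\diag(y,x)$. After absorbing constants into $P$
and $Q$, we may therefore assume that $\Xi=\diag(\xi(x),\eta(y))$ in block form. Since
$xy-t$ kills $F$, we have $\Phi\cdot(\Psi(P,Q)+\epsilon\Xi')=xy-t$ for some $\Xi'$.
Setting $y=0$ in the upper left block gives $t-QP+\epsilon x\xi(x)=0$, so $QP=t$ and
$\epsilon\xi=0$. The lower right block gives $PQ=t$ and $\epsilon\eta=0$ in the same way.
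\end{proof}

\begin{rem} Condition (II) is stronger than asking that $\delta$ be an isomorphism away
from the nodes. For instance, take $R=\CC[\epsilon]/(\epsilon^2)$, $t=0$, and
$F=F(0,0)$ with $a=r=3$. The map $\delta=(x,y^2-\epsilon y)$ is an isomorphism away from
the node, but is not of the form \eqref{shape}. It is the tangent vector to a
deformation in which a zero of $\delta$ moves off the node.
\end{rem}

We next determine the structure of the rings which have appeared.

\begin{thm}\label{ring} The ring $B=B_{i,j}$ is flat over $\CC[t]$, and $B/tB$ is a
normal domain of dimension $a^2-1$ with rational singularities. The locus in
$\Spec B/tB$ over which $F(P,Q)$ is not free has codimension at least $3$.
\end{thm}

\begin{proof} The group $\SL(V)\times\SL(W)$ acts on $B$, and $B$ is positively graded
by $\deg P=i$, $\deg Q=j$, $\deg t=a$. Let $\xi_k$ be the upper left $k\times k$ minor
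of $P$, and let $\eta_k$ be the lower right $k\times k$ minor of $Q$. These are invariant
under the maximal unipotent subgroup $N$ consisting of upper triangular matrices on $V$
and lower triangular matrices on $W$.

As a $\GL(V)\times\GL(W)$-module, the ring $\CC[P,Q]/(PQ,QP)$ is the direct sum of one
irreducible module for each pair of partitions $\mu,\nu$ whose lengths add up to at most
$a$. Its highest weight vector is the product of the $\xi_k$ over the column lengths $k$
of $\mu$ and the $\eta_k$ over the column lengths of $\nu$. See \cite{st}; this also
follows from the decomposition of traceless tensors \cite[Thm.\ 1.1]{koi}, because the
part of bidegree $(p,q)$ consists of the $S_p\times S_q$-coinvariants in the product of
the spaces of traceless tensors for $V$ and for $W$. In particular the $N$-invariants
are generated by the $\xi_k$ and $\eta_k$.

In characteristic $0$, a surjection of modules induces a surjection on $N$-invariants.
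Modulo $t$, the equations \eqref{minors} give $\xi_k=0$ for $k>j$, $\eta_k=0$ for $k>i$,
and $\xi_j=\eta_i$. Hence $B^N/tB^N=(B/tB)^N$ is generated by the $a-1$ elements
$$\xi_1,\dots,\xi_j,\ \eta_1,\dots,\eta_{i-1}.$$
By the graded Nakayama lemma, these elements and $t$ generate $B^N$. When $t$ is
invertible, the equations of $B$ amount to $Q=tP^{-1}$ and $\det P=t^i$. Taking $P$
diagonal, we see that our $a$ generators can assume arbitrary nonzero values. So $B^N$ is
a polynomial ring on them.

The $t$-torsion of $B$ is therefore a submodule without nonzero $N$-invariants, and it
vanishes. This proves flatness, and shows that $B$ is a domain of dimension $a^2$. Also
$(B/tB)^N$ is a polynomial ring. A finitely generated algebra with a rational action of a
connected reductive group is a normal domain with rational singularities if its ring of
$N$-invariants is one \cite[Thm.\ 6]{po}, \cite[Thm.\ D.5]{ti}. This applies to $B/tB$.

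At a point with $t=0$, the fiber of $F(P,Q)$ at the node has dimension
$2a-\rk P-\rk Q$, so $F(P,Q)$ is free exactly when $\rk P+\rk Q=a$. We have
$\rk P\leq j$ and $\rk Q\leq i$. By the case $k=j$ of \eqref{minors}, one of these is an
equality if and only if the other is. So $\rk P+\rk Q\leq a-2$ on the non-free locus.
Choosing first $P$ and then $Q:\coker P\to\ker P$, we find that the pairs with $PQ=QP=0$
and $\rk P+\rk Q=a-l$ form a set of dimension $a^2-l^2$. The non-free locus thus has
dimension at most $a^2-4$.
\end{proof}

\section{Flatness and semistable reduction}

\begin{thm}\label{flat} The stack $\cS$ is algebraic, and forgetting $\delta$ defines an
affine morphism of finite type $\cS\to\cU$. The morphism $\cS\to\Mbar$ is flat. Its
fibers are irreducible and normal with rational singularities, and in particular
Cohen-Macaulay. The open substack where $F$ is locally free is $\Bun$, and its complement
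has codimension at least $3$ in every fiber.
\end{thm}

\begin{proof} We may fix a marking. As $\cO_X$ is flat over $T$, the maps
$\bigwedge^rF\to\cO_X$ are parametrized by an affine scheme of finite type over the base
of $F$ \cite[7.7.8]{ega}, and (I) is an open condition.

We claim that, given (I), condition (II) is closed. Locally on $T$, choose a large
multiple $D$ of $\sum p_\nu$ and a map $\vp:\cO(-D)^r\to F$ which is injective on fibers.
The cokernels of $\vp$ and of $\delta\circ\bigwedge^r\vp$ are finite and flat over $T$.
After shrinking $T$, they are supported in an affine open $X'\subseteq X$. Equating the
traces of all $f\in\cO(X')$ on these two modules defines a closed subscheme of $T$. By
Lemma \ref{residue}, a map from an Artin scheme factors through it exactly when (II)
holds there. This proves the claim. Taking $f=1$ gives $\chi(F)=r(1-g)$.

By Theorem \ref{calc}, the map $\delta$ of an $\SL_r$-sheaf is an isomorphism wherever
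$F$ is locally free. This identifies the locally free locus with $\Bun$. It also shows
that $\cS$ is closed in the locus where all the $p_\nu^*\delta$ are invertible, and that
locus is affine over $\cU$.

Now let $(F,\delta)$ be an $\SL_r$-sheaf on a singular fiber $C=X_{t_0}$, and let
$\Lambda=\widehat\cO_{T,t_0}$. At each node $z$, write
$\widehat\cO_{X,z}=\Lambda[[x,y]]/(xy-t_z)$. Let $\mathcal D_z$ be the category of
deformations of the local $\SL_r$-sheaf at $z$ over Artin $\Lambda$-algebras. The map from
deformations of $(F,\delta)$ to $\prod_z\mathcal D_z$ is formally smooth. Indeed, the
complement of the nodes is affine, so an $\SL_r$-bundle on it lifts along any surjection
of Artin rings. Its identifications with the given local lifts over the rings $K$ lift as
well, since $\SL_r$ is smooth, and formal gluing produces the required global lift.

So if $Z\to\cS_T$ is a smooth chart, the complete local ring of $Z$ at a point over
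$(F,\delta)$ is versal for $\prod_z\mathcal D_z$. By Theorem \ref{calc}, so is the
completion at the origin of the tensor product over $\Lambda$ of the rings
$$\Lambda\otimes_{\CC[t]}B_{i_z,j_z},\qquad t\mapsto t_z,$$
where $z$ runs over the nodes at which $F$ is not free. Any two versal objects are power
series extensions of a minimal one \cite[Tag 06T5]{sp}. The two $\Lambda$-algebras
therefore become isomorphic after adjoining power series variables. The isomorphism
respects the local deformations of $F$, and hence the Fitting ideals which define the
non-free locus.

Flatness, the singularities of the fibers and the codimension bound now follow from
Theorem \ref{ring}. Finally, $\cS_C$ is irreducible because it contains $\Bun_C$ as a dense
open substack.
\end{proof}

\begin{rem}\label{extend} Let $T$ be a smooth curve or $\Spec\CC[[\tau]]$, with a closed
point $0$. Let $F$ be a torsion-free sheaf on $X/T$, and let $\delta$ make it an
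$\SL_r$-sheaf over $T\smallsetminus 0$. If $\delta$ has neither a zero nor a pole along any
component of $X_0$, then it makes $F$ an $\SL_r$-sheaf over $T$. Indeed, $\delta$ is then
defined away from finitely many points of the Cohen-Macaulay surface $X$, so it extends
across them. Condition (I) is clear, and (II) is closed.
\end{rem}

\begin{notn} Let $X$ be a stable curve over $\CC[[\tau]]$ with smooth generic fiber and
with a marking. Let $(E,\delta)$ be a semistable $\SL_r$-bundle on the generic fiber. A
{\bf model} of $E$ is an extension of $E$ to a torsion-free sheaf over some
$\CC[[\tau^{1/m}]]$. We identify a model with its further base changes. The total space is
a normal surface, and models are the same as reflexive extensions. They correspond
bijectively to choices of a lattice in the generic stalk of $E$ at each generic point of the
special fiber.

Write $F_0$ for the special fiber of a model $F$. Let $o_\nu(F)$ be the order of vanishing
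of $\delta$ on $\bigwedge^rF$ along the component met by $p_\nu$, normalized so that $\tau$
has order $1$. Fix a model $F^*$, and put
$$h(F)=\tfrac1m\bigl(\chi(F/F')-\chi(F^*/F')\bigr),\qquad
h_\be(F)=h(F)-\textstyle\sum_\nu e_\nu o_\nu(F),$$
where $F'\subseteq F\cap F^*$ is any model and all three are defined over
$\CC[[\tau^{1/m}]]$. These numbers do not depend on $F'$ or on $m$. For $F'\subseteq F$ we
have
\begin{equation}\label{height}
h_\be(F)-h_\be(F')=\tfrac1m\chi_\be(F/F').
\end{equation}
In particular $h_\be(\tau^cF)=h_\be(F)$ for $c\in\QQ$, since $\chi_\be(F_0)=0$.
\end{notn}

\begin{thm}\label{reduction} After a finite base change, $(E,\delta)$ extends to a
semistable $\SL_r$-sheaf on $X$.
\end{thm}

\begin{proof} Take the marking to have one section through each component of the special
fiber, and write $\one=(1,\dots,1)$. By Remark \ref{extend}, we need a polarization $\be$ and
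a model $F$ such that $F_0$ is $\be$-semistable and $o(F)=0$. We will choose $\be$ so as to
minimize the maximum of $h_\be$.

Consider the real affine space $\sum e_\nu=g-1$, with the hyperplanes
$\sum r_\nu e_\nu=l$, where $l\in\ZZ$ and the integers $0\leq r_\nu\leq r$ are not all equal.
This arrangement is locally finite, and its closed chambers are bounded rational polytopes.
(If $n=1$, the space is a single point.) A sheaf which is semistable at an interior point of
a chamber is semistable on the whole closed chamber. By Theorem \ref{simpson}(ii), each
chamber has a model whose special fiber is semistable on it. By Lemma \ref{models}(i) below,
this model computes the function
$$H(\be)=\max_Fh_\be(F)$$
on the chamber. So $H$ is finite, and affine on each closed chamber. There are models for
which $o(F)$ is plus or minus any standard basis vector, so $H(\be)\geq\max_\nu|e_\nu|-c$ for
a constant $c$. Hence $H$ attains its minimum, and does so at a vertex $\be$ of the
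arrangement. This $\be$ is rational.

Let $F_1,\dots,F_k$ be the models attached to the chambers containing $\be$. They all have
$\be$-semistable special fiber. For every small $u\in\RR^n$ with $\sum u_\nu=0$, there is an
$l$ with
$$H(\be)\leq H(\be+u)=H(\be)-u\cdot o(F_l).$$
So no such $u$ is positive on all the $o(F_l)$. It follows that the convex hull of the
$o(F_l)$ meets $\RR\one$, and then some rational convex combination lies in $\QQ\one$. By
Lemma \ref{models}(ii), there is a model $F$ with $\be$-semistable special fiber and
$o(F)=c\one$ for some $c\in\QQ$. The model $\tau^{-c/r}F$ has the required properties.
\end{proof}

The first part of the following lemma is based on Langton's elementary modifications
\cite{la}.

\begin{lem}\label{models} Let $\be$ be any real polarization.
\begin{enumerate}
\item[(i)] A model $F$ has $\be$-semistable special fiber if and only if it maximizes
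$h_\be$.
\item[(ii)] The set of vectors $o(F)$, for $F$ maximizing $h_\be$, is closed under rational
convex combinations.
\end{enumerate}
\end{lem}

\begin{proof} Renaming the uniformizer, we may assume that the models given in each step are
defined over $\CC[[\tau]]$.

If $F_0$ is not semistable, choose a saturated $G\subseteq F_0$ with $\chi_\be(G)>0$. The
kernel $F'$ of $F\to F_0/G$ is a model, and \eqref{height} gives
$h_\be(F')=h_\be(F)+\chi_\be(G)$. Conversely, let $F_0$ be semistable and let $F'$ be any
model. Multiplying by a power of $\tau$, we may assume $F'\subseteq F$. The $\tau$-adic
filtration of $F/F'$ has graded pieces which are quotients of $F_0$. Each has
$\chi_\be\geq0$, so $h_\be(F')\leq h_\be(F)$. This proves (i).

For models $F,F'$, the intersection $F\cap F'$ is a model. So is the reflexive hull
$F\vee F'$ of $F+F'$, which contains $F+F'$ with finite colength. By \eqref{height},
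$$h_\be(F\cap F')+h_\be(F\vee F')\geq h_\be(F)+h_\be(F').$$
The set of maximizers is therefore closed under $\cap$ and $\vee$, as well as under
multiplication by rational powers of $\tau$. Given maximizers $F,F'$ and a rational
$\lambda\in[0,1]$, we obtain for $b\gg0$ a maximizer
$$F^\lambda=\bigvee_{c\in\ZZ,\ |c|\leq b}
\bigl(\tau^{\lambda c}F\cap\tau^{(\lambda-1)c}F'\bigr).$$
At a generic point of the special fiber, choose a basis $v_k$ of $F$ such that
$\tau^{c_k}v_k$ is a basis of $F'$. Then $F^\lambda$ has basis $\tau^{m_k}v_k$, where
$$m_k=\min_c\max\{\lambda c,\ (\lambda-1)c+c_k\}=\lambda c_k.$$
Thus $o(F^\lambda)=(1-\lambda)o(F)+\lambda\,o(F')$, which proves (ii).
\end{proof}

\section{The main theorems}

By Theorem \ref{flat}, the stack $\cS$ and its fibers are normal, and sections of $\Theta^m$
extend uniquely from $\Bun$. Hence $\cA_m$ is also the direct image of $\Theta^m$ from $\cS$,
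and its fiber at $C$ is $H^0(\cS_C,\Theta^m)$. In particular, the conformal blocks define a
morphism $q$ to $\cX$ from the complement of their common zero locus in $\cS$.

\begin{thm}\label{main} An $\SL_r$-sheaf on a stable curve is semistable if and only if some
conformal block of positive level is nonzero at it. The stack $\cS^{ss}$ is open in $\cS$,
and flat and of finite type over $\Mbar$. For every scheme $T$ of finite type over $\Mbar$,
the morphism
$$q:\cS_T^{ss}\longrightarrow\cX_T$$
is a good moduli space. In particular, it is universal for maps from $\cS_T^{ss}$ to algebraic
spaces.
\end{thm}

\begin{proof} The property of being a good moduli space is stable under base change and is
\'etale local on the target \cite[Prop.\ 4.7]{al}, and it implies the universal property
\cite[Thm.\ 6.6]{al}. So we may assume that $T$ is connected, affine and \'etale over $\Mbar$,
and that $X/T$ has a marking. By Theorem \ref{flat}, $\cS_T$ is normal and irreducible. Let
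$\cS^\be\subseteq\cS_T$ be the preimage of $\cU_T^\be$, so that $\cS^{ss}_T$ is the union of
the open substacks $\cS^\be$. Each of these contains the dense open substack $\cS^\circ$ of
semistable bundles on smooth fibers.

Fix $\be$, and let $\sigma$ be a section over $U_T^\be$ of a positive power of the ample line
bundle of Theorem \ref{simpson}(i). It pulls back to a section of some $\Theta_\be^m$ on
$\cU_T^\be$. On $\cS_T$ the map $\delta$ trivializes each $\det p_\nu^*F$, so $\sigma$ gives a
section of $\Theta^m$ on $\cS^\be$.

We first show that $\sigma$ extends to $\cS_T$ and vanishes outside $\cS^\be$. Consider an arc
$\Spec\CC[[\tau]]\to\cS_T$ with generic point in $\cS^\circ$. It is given by a model $F$ of a
semistable bundle $E$. Each model determines a lattice in the line $\Theta_\be^m(E)$. For
models $F'\subseteq F''$ over $\CC[[\tau]]$, the lattice $\det R\pi_*F'$ is
$\tau^{\chi(F''/F')}\det R\pi_*F''$, and the lattice $\det p_\nu^*F'$ is
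$\tau^{o_\nu(F')-o_\nu(F'')}\det p_\nu^*F''$. Therefore, for any model $F'$ over
$\CC[[\tau]]$,
$$\Theta_\be^m(F')=\tau^{m(h_\be(F')-h_\be(F))}\,\Theta_\be^m(F).$$
Choose $F'$ with $\be$-semistable special fiber. It defines an arc in $\cU_T^\be$, so
$\sigma(E)$ lies in $\Theta^m_\be(F')$. By Lemma \ref{models}(i), the order of $\sigma$ along
our original arc is then nonnegative, and it is positive if $F_0$ is not $\be$-semistable.
Every closed point of a smooth chart of $\cS_T$ is the center of such an arc. By normality
$\sigma$ is regular on $\cS_T$, and it vanishes outside $\cS^\be$, as claimed.

Thus $\sigma\in\cA_m(T)$, and its nonvanishing locus $\cS_\sigma\subseteq\cS_T$ is the preimage
of the affine open subset of $U_T^\be$ where $\sigma\neq0$. As $\sigma$ varies, these loci cover
$\cS^\be$. Since $\cS^\be\to\cU_T^\be$ is affine, the morphism
$\cS_\sigma\to\Spec\Gamma(\cS_\sigma,\cO)$ is a good moduli space \cite[Lem.\ 4.14]{al}.

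We next check that $\Gamma(\cS_\sigma,\cO)$ is the homogeneous localization $\cA(T)_{(\sigma)}$.
Some care is needed because $\cS_T$ is not quasi-compact. On a smooth curve of genus $g\geq2$,
the unstable bundles have codimension at least $2$ in $\Bun_C$. The singular fibers of $X/T$ lie
over finitely many irreducible divisors of $T$, and the preimage of each in $\cS_T$ is an
irreducible divisor. Let $\mathcal W$ be the union of $\cS^\circ$ and a quasi-compact open
substack meeting each of these divisors. Then $\mathcal W$ is quasi-compact, and its complement
has codimension at least $2$. Any function on $\cS_\sigma$, multiplied by a power of $\sigma$,
extends to $\mathcal W$, and then to $\cS_T$ by normality. This gives the equality.

Let $M\subseteq\cX_T$ be the union of the open sets $D_+(\sigma)$, over all $\be$ and all
$\sigma$ as above. We have shown that $q^{-1}(M)=\cS_T^{ss}$, and that $\cS_T^{ss}\to M$ is a
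good moduli space. Since $M$ is Noetherian, finitely many $\cS_\sigma$ cover $\cS_T^{ss}$, which
is therefore of finite type.

It remains to see that $M=\cX_T$. The scheme $\cX_T$ is integral, and the part of $M$ over the
locus of smooth curves is open and nonempty. So any closed point of $\cX_T$ is the center of an
arc whose generic point lies in that part of $M$. After a finite base change, this generic point
lifts to a semistable $\SL_r$-bundle. By Theorem \ref{reduction}, after a further base change the
bundle extends to an arc in $\cS_T^{ss}$ over the same arc of $T$. Since $\cX_T$ is separated, the
image of this arc under $q$ is the arc we started with. Its center thus lies in $M$.
\end{proof}

Finally, we describe the points of $\cX$.

\begin{thm}\label{points} For any stable curve $C$, the map $q$ induces a bijection from the set
of isomorphism classes of polystable $\SL_r$-sheaves on $C$ to the set of closed points of
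$\cX_C=\Proj\bigoplus_mH^0(\Bun_C,\Theta^m)$.
\end{thm}

\begin{proof} The closed points of a good moduli space correspond bijectively to the closed points
of the stack \cite[Prop.\ 9.1]{al}. So we must show that $(F,\delta)$ is closed in $\cS_C^{ss}$ if
and only if it is polystable. We index polarizations by the components of $C$.

Suppose that $F$ is $\be$-polystable. By the proof of Theorem \ref{main}, $\cS_C^\be$ is the
preimage of an open subset of $\cX_C$, so it contains the closure of $(F,\delta)$ in $\cS_C^{ss}$.
As $F$ is closed in $\cU_C^\be$, this closure lies in $[Y/\Aut F]$, where $Y$ is the scheme of
$\SL_r$-structures on $F$. The stabilizer of any point of $Y$ consists of the automorphisms having
determinant $1$ at the generic points of $C$. All orbits in $Y$ thus have the same dimension, so
they are closed.

Conversely, suppose that $(F,\delta)$ is closed. The real polarizations for which $F$ is semistable
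form a rational polyhedron, since for each rank vector $\rk G=(\rk_\nu G)$ only the largest value
of $\chi(G)$ matters. Choose a rational $\be$ in its relative interior, and call $G\subseteq F$
tight if $\chi_\be(G)=0$. Tight subsheaves are saturated, and are closed under sums and
intersections. We must show that every tight $G$ is a direct summand.

By the choice of $\be$, the cone of vectors $u$ with $\sum u_\nu=0$ and $u\cdot\rk G'\leq0$ for all
tight $G'$ is a linear subspace. Hence $u\cdot\rk G$ vanishes on it. By Farkas' lemma, $-\rk G$ is
a nonnegative rational combination of the $\rk G'$, modulo $\QQ\one$. Clearing denominators, we
obtain a list of tight subsheaves $G_1,\dots,G_b$, with $G$ among them and repetitions allowed, such
that $\sum\rk G_k=c\one$ for some integer $c$.

If two members of the list are incomparable, replace them by their intersection and their sum. This
preserves $\sum\rk G_k$ and strictly increases the sum of the squares of the total ranks. After
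finitely many steps we reach a chain $H_1\subseteq\dots\subseteq H_b$. Put $H_k=0$ for $k\leq0$ and
$H_k=F$ for $k>b$. The Rees module $\bigoplus_kH_k\tau^k$ is a torsion-free sheaf on
$C\times\mathbb A^1$ over $\mathbb A^1$, whose special fiber $\gr F=\bigoplus H_k/H_{k-1}$ is
$\be$-semistable. The order of $\delta$ along each component of the special fiber is
$$\textstyle\sum_kk\,(\rk_\nu H_k-\rk_\nu H_{k-1})=(b+1)r-c,$$
independently of $\nu$. Dividing $\delta$ by this power of $\tau$ and applying Remark \ref{extend},
we obtain a family of semistable $\SL_r$-sheaves. Its fibers over $\tau\neq0$ are isomorphic to
$(F,\delta)$. Since this point is closed, $\gr F\cong F$.

Now for $H=H_k$, left exactness gives
\begin{align*}
\dim\Hom(F/H,F)&\leq\dim\Hom(F/H,H)+\dim\Hom(F/H,F/H)\\
&\leq\dim\Hom(F/H,\gr F).
\end{align*}
Equality must hold throughout. So the identity of $F/H$ lifts to $F$, and $H$ is a direct summand.

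To return to the original list, suppose that $G'\cap G''$ and $G'+G''$ are both summands of $F$, and
let $F'$ be a complement to $G'\cap G''$. Then
$$G'+G''=(G'\cap G'')\oplus(G'\cap F')\oplus(G''\cap F'),$$
so $G'$ and $G''$ are summands too. Undoing the replacements one at a time, we conclude that $G$ is a
direct summand.
\end{proof}

\begin{rem} For $r\geq3$, no single polarization accounts for all of $\cX_C$ in general. Let $C$
consist of smooth curves of genera $g_1,g_2$ meeting at one point $p$. For $0<i<r$, take polystable
bundles $E_1,E_2$ of rank $r$ on the two components, with determinants $\cO(-ip)$ and $\cO(-(r-i)p)$.
By Theorem \ref{calc}, $E_1\oplus E_2$ is an $\SL_r$-sheaf, given at the node by the origin of
$\Spec B_{i,r-i}$. It is polystable for $e_1=g_1-1+i/r$, and is semistable for no other polarization.
\end{rem}

\end{document}
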